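\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\re}{\mathbb{R}}
\newcommand{\cpx}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Linear Degree Bounds and Tight Relaxations]
{Linear Degree Bounds for Hilbert's 17th Problem and
Tight Relaxations for Polynomial Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines how the degrees in Hilbert's 17th problem grow
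when the number $n$ of variables is fixed.
We show that every nonnegative polynomial of degree $d$ becomes a sum of squares
after multiplication by a nonzero sum of squares of degree $O_n(d)$.
This growth rate is optimal for every $n\geq 2$.
The same bound holds for systems of strict inequalities,
with $d$ the sum of the degrees.
It yields semidefinite relaxations for inequality constrained
polynomial optimization that are tight at an order linear in $d$,
whenever the strictly feasible points are dense in the feasible set.
Neither compactness nor the existence of a minimizer is needed.
The constant depends only on $n$, but the proof does not make it explicit.
\end{abstract}

\maketitle

\section{Introduction}

Let $f,c_1,\ldots,c_m$ be real polynomials in $x=(x_1,\ldots,x_n)$.
We consider the problem
\begin{equation}\label{pop}
\left\{\begin{array}{rl}
f_{\min}:=\inf & f(x)\\
s.t. & c_1(x)\geq 0,\ \ldots,\ c_m(x)\geq 0.
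\end{array}\right.
\end{equation}
A semidefinite relaxation of order $k$ proves lower bounds for $f_{\min}$
by identities that involve sums of squares (SOS) of degree at most $2k$.
It is {\it tight} if its best bound is $f_{\min}$.
The order at which tightness can be guaranteed
is governed by degree bounds for certificates of nonnegativity.

\subsection{Sum of squares multipliers}

Artin \cite{Art} solved Hilbert's 17th problem:
if $f\geq 0$ on $\re^n$, then there is a nonzero SOS polynomial $q$,
called a {\it multiplier}, such that $qf$ is SOS.
Let $D(n,d)$ be the least number such that every nonnegative polynomial
of degree at most $d$ in $n$ variables has a multiplier of degree at most $D(n,d)$.
Once the degree of $q$ is fixed, the search for $q$ is a semidefinite program (SDP).
So $D(n,d)$ gives the size of an SDP
that decides nonnegativity for all such polynomials.

\subsection{Some existing work}

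Lasserre's hierarchy \cite{Las} has finite convergence under the archimedean
condition and the standard optimality conditions \cite{Nie14}.
Finite convergence can also be forced by adding equations for critical points,
as in \cite{NDS,Nie13}. Nie \cite{Nie19} does this with polynomial expressions
for Lagrange multipliers, and that work is the starting point of this paper.
These methods require the infimum to be achieved at a critical point,
and \cite{Nie19} gives no bound for the order at which tightness occurs.

Multipliers need no such assumption, but their degrees have been hard to control.
For positive definite forms, Reznick \cite{Rez} gave a bound
that depends on the coefficients.
For $n=2$, Hilbert's work \cite{Hil} gives $D(2,d)=O(d^2)$.
Blekherman, Sinn, Smith and Velasco \cite{BSSV} improved the constant.
For general $n$, the best published bound that we know is the tower
\[
D(n,d)\leq 2^{2^{2^{d^{4^n}}}}
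\]
of Lombardi, Perrucci and Roy \cite{LPR}.
Sharp bounds are known on finite sets \cite{BGP} and on curves \cite{BSV}.
In the other direction, Blekherman, Smith and Velasco
\cite[Theorem~1.2]{BSV} proved a lower bound for ternary forms, which gives
\begin{equation}\label{lower}
D(n,d)\geq d-4 \qquad (n\geq 2,\ d \mbox{ even}).
\end{equation}

\subsection{New contributions}

We show that \eqref{lower} is the true growth rate in every dimension $n \geq 2$.

\begin{theorem}\label{thm:h17}
For every $n$ there is an integer $C_n$ such that $D(n,d)\leq 2C_n d$ for all $d$.
\end{theorem}

Thus a nonnegative polynomial of degree $d$ is a sum of squares of rational
functions whose numerators and denominators have degree $O_n(d)$.
Theorem~\ref{thm:h17} is the case $m=1$, $g_1=-f$ of the next one.
For $I\subseteq[m]:=\{1,\ldots,m\}$, write $g^I:=\prod_{j\in I}g_j$.

\begin{theorem}\label{thm:main}
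For every $n$ there is an integer $C_n$ with the following property.
Let $g_1,\ldots,g_m\in\re[x]$ be nonzero, and let $d\geq \max\{1,\sum_j\deg g_j\}$
be an integer. If no point of $\re^n$ satisfies $g_1>0,\ldots,g_m>0$,
then there are SOS polynomials $\sigma_I$ of degree at most $2C_nd$,
not all zero, such that
\begin{equation}\label{cert}
\sum_{I\subseteq[m]}\sigma_I\, g^I=0 .
\end{equation}
\end{theorem}

For optimization, the consequences are:
\begin{itemize}
\item Under a weak constraint qualification, \eqref{pop} has a relaxation that is
tight at the order $C_n(\deg f+\sum_j\deg c_j)$.
The order does not depend on the coefficients.
\item The feasible set may be unbounded, and the infimum need not be achieved.
\item For fixed $n$, nonnegativity is decided by one SDP whose matrix size is
proportional to the number of coefficients of the polynomial.
\end{itemize}

Section~\ref{sc:pre} collects the results that we quote.
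Section~\ref{sc:rlx} derives the relaxations and outlines the proof of
Theorem~\ref{thm:main}. That proof occupies Sections~\ref{sc:pt}--\ref{sc:end}.
Section~\ref{sc:dis} lists what remains open.

\section{Preliminaries}\label{sc:pre}

\noindent{\bf Notation}
For a complex vector $\xi$, the symbol $|\xi|$ is its Hermitian norm.
For a vector $a$ over a ring, $a^Ta$ is the sum of the squares of its entries.
The set of SOS polynomials of degree at most $2k$ is $\Sigma[x]_{2k}$.
We use \cite{BCR} for real algebra and \cite{Chi} for complex analytic sets.

\subsection{Two $L^2$ theorems}
Let $M$ be a Stein manifold of dimension $n$.
For a holomorphic $n$-form $\omega$, let $|\omega|^2$ be the associated measure.
We need the following special cases of the division and extension theorems.

\begin{theorem}[Skoda \cite{Sko}; see also \cite{Dem}]\label{thm:sko}
Let $p=(p_j)\neq 0$ be a finite tuple of holomorphic functions on $M$,
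and let $\psi$ be plurisubharmonic. Every holomorphic $n$-form $\omega$
for which the right side below is finite can be written as
$\omega=\sum_jp_j\omega_j$, with holomorphic $n$-forms $\omega_j$ satisfying
\[
\sum_j\int_M|\omega_j|^2|p|^{-2n-2}e^{-\psi}
\leq (n+1)\int_M|\omega|^2|p|^{-2n-4}e^{-\psi}.
\]
\end{theorem}

\begin{theorem}[Ohsawa \cite{Ohs}]\label{thm:ohs}
Let $w:M\to\cpx^n$ be holomorphic and vanish on a finite set $Z$,
and let $(c_a)_{a\in Z}$ be complex numbers.
There is a holomorphic $n$-form $\omega$ that equals
$c_a\,dw_1\wedge\cdots\wedge dw_n$ at each $a\in Z$, with
\[
\int_M|\omega|^2(1+|w|^2)^{-n-1}\leq C\sum_{a\in Z}|c_a|^2 .
\]
The constant $C$ depends only on $n$.
\end{theorem}

\subsection{Ultrapowers}
As in \cite{DS}, a degree bound is proved by passing to an ultrapower.
Fix a nonprincipal ultrafilter on $\mathbb{N}$.
An {\it internal} object is the class of a sequence of ordinary objects,
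and ordinary theorems apply to it term by term.
Constant sequences are called {\it standard}.
Let $\bR,\bC$ be the ultrapowers of $\re,\cpx$.
A number in $\bC$ is {\it finite} if its modulus is below some standard number.
The finite numbers form a valuation ring $\mc{O}$.
Its place is the standard part $\st:\bC\to\cpx\cup\{\infty\}$.
We write $a\approx b$ if $a-b$ is infinitesimal.
By {\it saturation} we mean the fact that countably many internal conditions
have a common solution if every finite subfamily has one.

If $Z$ is an internal subset of a standard manifold $\Omega$,
its {\it shadow} $\st Z$ is the set of standard points of $\Omega$
that are infinitely close to $Z$.

\begin{lemma}\label{lm:bis}
Let $Z$ be an internal closed analytic subset of pure dimension $p$
in a standard complex manifold $\Omega$.
Suppose its volume in each standard compact set is a finite number.
\begin{itemize}
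\item[i)] The shadow $\st Z$ is analytic of dimension at most $p$.
\item[ii)] Let $\Omega\subseteq\cpx^r$, let $\pi:\cpx^r\to\cpx^p$ be a standard
linear map, and let $y$ be isolated in $\st Z\cap\pi^{-1}(\pi y)$.
There is a standard ball $\Omega'\Subset\Omega$ about $y$ such that
$Z\cap\partial\Omega'\cap\pi^{-1}(P)=\emptyset$ for all small standard
polydiscs $P\ni\pi y$. The map $\pi:Z\cap\Omega'\cap\pi^{-1}(P)\to P$ is proper,
and the sizes of its fibers have a standard bound.
\end{itemize}
\end{lemma}
\begin{proof}
The shadow is the limit of a subsequence with locally bounded volumes,
so i) is Bishop's theorem \cite{Bis}.
For ii), take $\partial\Omega'$ disjoint from $\st Z\cap\pi^{-1}(\pi y)$,
and take $\overline P$ disjoint from $\pi(\st Z\cap\partial\Omega')$.
The map is then proper, so it is a branched covering (possibly empty).
Its degree is bounded in terms of the volume of $Z\cap\Omega'$.
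\end{proof}

\begin{lemma}\label{lm:emb}
Let $F\subseteq F_1$ be countable subfields of $\bC$.
\begin{itemize}
\item[i)] Every embedding $\iota:F\to\bC$ with $\st\circ\,\iota=\st$
extends to an embedding of $F_1$ with the same property.
\item[ii)] If $\st F\subseteq\re\cup\{\infty\}$, then there is such an
embedding with $\iota(F)\subseteq\bR$.
\end{itemize}
\end{lemma}
\begin{proof}
i) Algebraically closed valued fields eliminate quantifiers in the language with
sorts for the residue field and the value group \cite[Theorem~2.1.1]{HHM}.
So $\iota$, together with the identity on the residue field $\cpx$, is elementary.
Hence any finite set of equations, inequations and prescribed standard parts
that is realized in $F_1$ over $F$ is realized in $\bC$ over $\iota(F)$.
Prescribing a standard part amounts to countably many internal conditions,
so saturation gives the extension.

ii) By the Baer--Krull theorem \cite[\S10.1]{BCR}, the field $F$ has an ordering
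that is compatible with $\st$ and induces the usual ordering on the residue field.
By saturation, every countable ordered field embeds in $\bR$.
Such an embedding preserves comparisons with rationals, so it preserves $\st$.
\end{proof}

\section{Tight relaxations of linear order}\label{sc:rlx}

In \eqref{pop}, assume that $f$ is not constant and that the feasible set is
not empty. Put $d:=\deg f+\sum_j\deg c_j$ and
$\mc{P}_k(c):=\sum_{I\subseteq[m]}c^I\,\Sigma[x]_{2k}$.
The relaxation of order $k$ is
\begin{equation}\label{rlx}
\left\{\begin{array}{rl}
f_k:=\sup & \gamma\\
s.t. & q\cdot(f-\gamma)\in\mc{P}_k(c),\quad 0\neq q\in\mc{P}_k(c).
\end{array}\right.
\end{equation}
Suppose the open set $\{c>0\}:=\{c_1>0,\ldots,c_m>0\}$ is not empty.
A sum $\sum_I\sigma_Ic^I$ with SOS coefficients, not all zero,
is positive on a dense subset of it.
So $q\neq0$ can be imposed by requiring the Gram matrices of $q$
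to have total trace one.
For fixed $\gamma$, the constraint in \eqref{rlx} is then an SDP.

\begin{theorem}\label{thm:rlx}
Let $k\geq C_nd$.
\begin{itemize}
\item[i)] Suppose the feasible set is the closure of $\{c>0\}$.
Then $\gamma$ is feasible for \eqref{rlx} if and only if $\gamma\leq f_{\min}$.
In particular $f_k=f_{\min}$.
\item[ii)] Suppose instead that $f_{\min}$ is finite and that
$\{f\leq f_{\min},\ c\geq-\eps_0\}$ is bounded for some $\eps_0>0$.
Then $f_{\min}$ is the supremum of the $\gamma$ that are feasible for \eqref{rlx}
with $c$ replaced by $c+\eps$, for some $\eps>0$.
\end{itemize}
\end{theorem}

\noindent{\it Remark:}
The hypothesis of i) holds if the active gradients are linearly independent at every
feasible point. So it holds for the nonsingular tuples of \cite{Nie19}.
Item ii) needs no constraint qualification,
and it covers equations written as pairs of inequalities.

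\begin{proof}
i) If $\gamma$ is feasible, then $f\geq\gamma$ on a dense subset of $\{c>0\}$,
hence on the closure of $\{c>0\}$.
If $\gamma\leq f_{\min}$, apply Theorem~\ref{thm:main} to $c_1,\ldots,c_m,\gamma-f$.
We get $p=q(f-\gamma)$ with $p,q\in\mc{P}_k(c)$, where some SOS coefficient
is nonzero. So $p$ and $q$ are not both zero, and therefore $q\neq0$.

ii) The feasible set lies in $\{c+\eps>0\}$,
so every such $\gamma$ is at most $f_{\min}$.
If $\gamma<f_{\min}$, then by compactness $\{c+\eps>0,\ f<\gamma\}$
is empty for small $\eps$. Now argue as in i).
\end{proof}

The proof of Theorem~\ref{thm:main} is by contradiction.
A sequence of counterexamples gives an internal variety $X$ without real points.
We find a complex point of $X$ at which countably many prescribed functions
of degree $O(d)$ are nearly real (\S\ref{sc:pt}).
The degree of $X$ is comparable to the dimension of the space of such functions.
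This lets us put the point in a piece of $X$ where all these functions
have bounded complexity, however large $d$ is (\S\ref{sc:ch}).
We then move the point $n$ times along curves, keeping it nearly real,
until it is far from all branching (\S\ref{sc:cur}, \S\ref{sc:end}).
There, Theorem~\ref{thm:ohs} provides a function of degree $O(d)$
that is not nearly real.

\section{From a counterexample to a quasi-real point}\label{sc:pt}

\subsection{The counterexample}
Suppose Theorem~\ref{thm:main} fails for some $n\geq1$.
For each integer $c\geq1$, choose $d$ and a system $g_1,\ldots,g_m$ as in the theorem
that has no identity \eqref{cert} with $\sigma_I\in\Sigma[x]_{2k}$, $k=cd$.
For this $d$, choose $m$ minimal.

No product $g^J$ with $J\neq\emptyset$ is a square in $\cpx(x)$.
Otherwise $g^J=\pm h^2$ with $h\in\re[x]$.
For the minus sign, $h^2+g^J=0$ is an identity \eqref{cert}.
For the plus sign, the system stays infeasible when one $g_j$ with $j\in J$
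is dropped, against the minimality of $m$.
By Kummer theory, the ring
\[
A:=\re[x,y_1,\ldots,y_m]/(y_1^2-g_1,\ldots,y_m^2-g_m)
\]
is a domain, and so is $A\otimes\cpx$. Put $G:=g_1\cdots g_m$ and
\[
X:=\{(x,y)\in\cpx^{n+m}:\ y_j^2=g_j(x)\ (j\in[m]),\ G(x)\neq0\}.
\]
This is a smooth irreducible affine variety, and $x$ is a local coordinate system
at each of its points. It has no real points.
Let $A_l$ be the span of the $x^\alpha y^I$ with $|\alpha|\leq l$. Then
\[
\dim A_l=2^m\binom{l+n}{n},\qquad A_lA_{l'}\subseteq A_{l+l'+d},\qquad
N:=\dim A_d\geq \frac{2^md^n}{n!}.
\]

If $\sum_ia_i^2=0$ with $a_i\in A_k$ not all zero, then the coefficient of
$y^\emptyset$ in this equation is an identity \eqref{cert}.
So $0$ is not in the convex hull of the squares of unit vectors of $A_k$.
By separation (compare \cite{BSV}), there is a linear functional $L$ on $A$ with
\begin{equation}\label{Lpos}
L(a^2)>0\qquad\mbox{for all } 0\neq a\in A_k .
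\end{equation}

Integrals over $X$ are taken with respect to Lebesgue measure in $x$.

\begin{lemma}\label{lm:deg}
i) Any $n$ elements of $A_l\otimes\cpx$ have at most $2^m(l+d)^n$
isolated common zeros on $X$.\\
ii) If $h$ is holomorphic on $X$ and $\int_X|h|^2(1+|x|^2)^{-l}<\infty$,
then $Gh\in A_{l+d}\otimes\cpx$.
\end{lemma}
\begin{proof}
i) On the normalization of $\PP^n$ in $\cpx(X)$, which has degree $2^m$ over $\PP^n$,
these elements are sections of the pullback of $\mathcal{O}_{\PP^n}(l+d)$.
Apply B\'ezout's inequality.

ii) Write $h=\sum_Ih_I(x)y^I$ with $h_I$ holomorphic on $\{G\neq0\}$.
Summing over the fibers of $x$ shows that each $|h_I|^2|g^I|(1+|x|^2)^{-l}$
is integrable. So $|Gh_I|^2(1+|x|^2)^{-l-d}$ is integrable.
Hence $Gh_I$ extends to an entire function,
which is a polynomial of degree at most $l+d$.
\end{proof}

We now pass to the ultrapower of this sequence.
So $m,d,k,N,A,X,L$ are internal, $n$ is standard, and $k/d$ is infinite.
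An element of $A$ is {\it low} if it lies in $A_{cd}$ for a standard $c$.
A {\it low vector} is an internal vector, of possibly nonstandard length,
with all entries in one such $A_{cd}$.
The low elements form a domain. Let $K$ be its field of fractions.
It contains $\bR$ and is closed under each $\partial/\partial x_i$.
By \eqref{Lpos}, the set
\[
\mc{T}:=\{a^Ta/b^Tb:\ a,b \mbox{ low vectors},\ b\neq0\}
\]
is a preordering of $K$ that does not contain $-1$.
An ordering of $K$ is {\it admissible} if the elements of $\mc{T}$ are
nonnegative in it.

\subsection{A balanced basis}
The following is an analogue, for the functional $L$,
of Forster's isotropic position for a set of points \cite{For}.

\begin{prop}\label{pr:bal}
There is a basis $e=(e_1,\ldots,e_N)$ of $A_d$ with this property:
for every internal real matrix $T\succeq0$ with $\tr T\leq N/2$,
we have $e^TTe<e^Te$ in some admissible ordering.
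\end{prop}
\begin{proof}
Let $l=\lfloor k/2\rfloor$ and $N'=\dim A_l$.
For a low element $q$, let $M(q)$ be the matrix of the quadratic form
$\xi\mapsto L(q\xi^2)$ on $A_l$.
By \eqref{Lpos}, $M(a^Ta)\succ0$ for every low vector $a\neq0$.

Take any basis $e$, and minimize $\det M(e^TSe)$ over $S\succ0$ with $\det S=1$.
The minimum is achieved, because
$M(e^TSe)\succeq\lambda_{\max}(S)M((w^Te)^2)$ for some unit vector $w$.
Change the basis so that $S=I$ is a minimizer. The first order condition is
\[
\tr\big(M(e^Te)^{-1}M(e^TTe)\big)=\frac{N'}{N}\tr T
\qquad\mbox{for all symmetric }T.
\]
For $T$ as in the statement, at most $N'/2$ eigenvalues of the product on the left
are $\geq1$. So for $q:=e^Te-e^TTe$,
the matrix $M(q)$ has at least $N'/2$ positive eigenvalues.

By Artin--Schreier theory, it suffices to show that $-q\notin\mc{T}$.
Suppose $q\,b^Tb=-a^Ta$ with low vectors $a,b\neq0$.
Choose real symmetric matrices $E_i$, of some size $r$, that satisfy the Clifford
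relations $E_iE_j+E_jE_i=2\delta_{ij}I$.
Then $B:=\sum_ib_iE_i$ satisfies $B^TB=(b^Tb)I$.
For a large standard $c$, it maps $A_{l-cd}^r$ into $A_l^r$, and
\[
L\big(q\,(B\xi)^T(B\xi)\big)=-L(a^Ta\cdot\xi^T\xi)<0
\qquad(0\neq\xi\in A_{l-cd}^r).
\]
So the direct sum of $r$ copies of $M(q)$ has at least $r\dim A_{l-cd}$
negative eigenvalues. Hence $\dim A_{l-cd}\leq N'/2$.
But $l/d$ is infinite, so $\dim A_{l-cd}/N'\approx1$, a contradiction.
\end{proof}

\subsection{From orderings to complex points}
Skoda's theorem was applied to the effective Nullstellensatz in \cite{Bro}
and to Hermitian sums of squares in \cite{Var}.
Here it shows that inequalities in an ordering are reflected at complex points.

\begin{lemma}\label{lm:sko}
Let $p,q$ be low vectors with $q\neq0$. If $p^Tp\leq q^Tq$ in an admissible ordering,
then $|p(z)|<(n+2)|q(z)|$ for some $z\in X$.
\end{lemma}
\begin{proof}
Suppose $|q|\leq|p|/(n+2)$ on $X$.
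Let $\mc{H}$ be the space of holomorphic functions on $X$ with
\[
\|h\|^2:=\int_X|h|^2|p|^{-2n-2}(1+|x|^2)^{-n-1}<\infty .
\]
It contains each $p_j^{n+1}$, so it is not zero.
The conjugation $h(z)\mapsto\overline{h(\bar z)}$ preserves the norm.
By Lemma~\ref{lm:deg}~ii), $\mc{H}$ has an orthonormal basis $\phi$
that is fixed by conjugation, and $G\phi$ is a low vector.

For a tuple $(h_i)$ in $\mc{H}$, let $\Lambda(h_i)=(h_j')$ be the solution of
$\sum_jp_jh_j'=\sum_iq_ih_i$ that has least norm.
By Theorem~\ref{thm:sko} it exists, and $\|\Lambda\|^2\leq\theta:=(n+1)/(n+2)^2$.
The map $\Lambda$ is linear and commutes with conjugation,
so its matrix in the basis $\phi$ is real.
By its definition, $q\otimes\phi=\Lambda^T(p\otimes\phi)$. Hence
\[
(\theta\,p^Tp-q^Tq)\,\phi^T\phi=(p\otimes\phi)^T(\theta I-\Lambda\Lambda^T)(p\otimes\phi)
\in\mc{T}.
\]
So $0<q^Tq\leq\theta\,p^Tp\leq\theta\,q^Tq$ in the ordering, which is impossible.
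\end{proof}

\begin{defi}
Let $K_0$ be a countable subfield of $K$. A point $z\in X$ is {\it quasi-real}
(for $K_0$) if every nonzero $b\in K_0$ is holomorphic and nonzero at $z$,
and $\st b(z)\in\re\cup\{\infty\}$.
\end{defi}

Fix the basis $e$ of Proposition~\ref{pr:bal}. It embeds $X$ in $\PP^{N-1}$.
Let $Y$ be the closure of the image. Represent points of $Y$ by unit vectors,
and use the Fubini--Study distance $\arccos|\zeta^*\xi|$.
Let $B_\rho(z)$ be the open ball of radius $\rho$ in $Y$.

\begin{prop}\label{pr:pt}
Let $K_0\subseteq K$ be a countable subfield, and let $\mu_1,\mu_2,\ldots$
be internal measures on $Y$, each of mass at most $N$.
Then there is a quasi-real point $z$ with
\[
\mu_j(B_1(z))\leq 2^{j+6}(n+2)^2\qquad(j=1,2,\ldots).
\]
\end{prop}
\begin{proof}
By saturation, there is an internal measure $\mu$ of mass at most $N$ with
$\mu\geq2^{-j}\mu_j$ for all $j$.
Put $T:=\frac12\int\operatorname{Re}(\zeta\zeta^*)\,d\mu(\zeta)$.
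Then $\tr T\leq N/2$. Since $\cos1>1/2$,
\begin{equation}\label{Tball}
|T^{1/2}e(z)|^2\geq\frac14\int|\zeta^*e(z)|^2d\mu(\zeta)
\geq\frac1{16}|e(z)|^2\mu(B_1(z)).
\end{equation}
Take the ordering given by Proposition~\ref{pr:bal}.
For each $b\in K_0$, either $1/b$ or some $b-t$ with $t\in\re$
is infinitesimal in this ordering. Call that element $\eps_b$.

Write finitely many of the $\eps_b$ as $p_1/q_0,\ldots,p_J/q_0$ with low elements,
and let $M$ be a standard integer. Apply Lemma~\ref{lm:sko} to
\[
p:=(q_0T^{1/2}e,\ Mp_1e,\ \ldots,\ Mp_Je),\qquad q:=2q_0e .
\]
On a nonempty open subset of $X$, we get $|T^{1/2}e|\leq2(n+2)|e|$,
and $|\eps_b|\leq2(n+2)/M$ for the chosen $b$.
In this open set we can avoid the zeros and poles of the chosen nonzero $b$.
The conclusion follows from saturation and \eqref{Tball}.
\end{proof}

\section{Charts of bounded degree}\label{sc:ch}

This section chooses the field $K_0$ and the measures
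to which Proposition~\ref{pr:pt} is applied.

\subsection{Coordinate systems}
A tuple $v\in K^n$ is a {\it coordinate system} if $J:=\det(\partial v/\partial x)$
is not zero. Let $X_v$ be the normalization of $(\PP^1)^n$ in the function field
of $X$, by means of $v$. So $v:X_v\to(\PP^1)^n$ is a finite map.
The open set of $X$ where $v$ is holomorphic and $J\neq0$
is also an open subset of $X_v$.

Give $(\PP^1)^n$ the product Fubini--Study metric.
Let $\mu_v$ be the pullback of its volume to $X$.
Let $\rho_v$ be the pullback of the $(2n-2)$-dimensional volume to the ramification
divisor in $X_v$. The birational map $X_v\dashrightarrow Y$ is defined in
codimension one, so we can regard both as measures on $Y$.

\begin{lemma}\label{lm:mass}
The masses of $\mu_v$ and $\rho_v$ are at most a standard multiple of $N$.
\end{lemma}
\begin{proof}
Up to a standard factor, the mass of $\mu_v$ is the degree of $v$.
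By Lemma~\ref{lm:deg}~i), this is at most $2^m(cd)^n$ for a standard $c$.

Up to a standard factor, the mass of $\rho_v$ is the sum over $j$ of the number
of points of the ramification divisor on a generic curve
$\{v_i=\mbox{const},\ i\neq j\}$.
Let $q$ be a low common denominator of the $v_i$.
A prime divisor of $X_v$ along which $x_1,\ldots,x_n,G,q,J$ all have order zero
meets the above open set of $X$, so it is unramified.
Thus each point counted is a zero or a pole of one of these $n+3$ functions.
On a generic curve, a nonzero $b\in K$ has at most as many zeros, or poles,
as the degree of the map $((v_i)_{i\neq j},b)$.
This degree is zero or is bounded as above.
\end{proof}

\subsection{Separating functions}
A {\it box} is a standard open polydisc in $\cpx^n$
with center in $\mathbb{Q}^n$ and rational radii.
Let $v$ be a coordinate system with low common denominator $q$,
let $P$ be a box, and let $\tau\in P\cap\mathbb{Q}^n$.
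We construct a function $\beta_{v,P,\tau}\in K$.

Choose $\tau'\in\bR^n$ with $\tau'\approx\tau$, so generic that the fiber $Z$ of
$X_v$ over $\tau'$ lies in $X\setminus\{qJ=0\}$.
Since $X$ has no real points, conjugation acts on $Z$ without fixed points.
It also permutes the connected components $W$ of $v^{-1}(P)\subseteq X_v$.
So we can choose numbers $\chi_a$ $(a\in Z)$ with $\chi_{\bar a}=\overline{\chi_a}$,
such that on each $W$ they are distinct elements of
\begin{equation}\label{chi}
\{\pm\sqrt{-1}/j:\ 1\leq j\leq\deg(W\to P)\}.
\end{equation}
Apply Theorem~\ref{thm:ohs} on $X\setminus\{q=0\}$ with $w=v-\tau'$.
The extension of least norm depends linearly on the data.
Write it as $\sum_ac_a\phi_a\,dv_1\wedge\cdots\wedge dv_n$. Then
\begin{equation}\label{lag}
\phi_a(a')=\delta_{aa'}\quad(a,a'\in Z),\qquad
\int_X\Big|\sum_ac_a\phi_a\Big|^2\frac{|J|^2}{(1+|v-\tau'|^2)^{n+1}}\leq C|c|^2,
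\end{equation}
where $C$ is standard. Also, $\phi_{\bar a}$ is the conjugate of $\phi_a$. Define
\[
\beta_{v,P,\tau}:=\sum_a\chi_a\phi_a^2\Big/\sum_a\phi_a^2 .
\]
By \eqref{lag}, $q^{n+1}J\phi_a$ is square integrable for the weight
$(|q|^2+|qv-q\tau'|^2)^{-n-1}$. So it extends holomorphically to $X$.
By Lemma~\ref{lm:deg}~ii), all $Gq^{n+1}J\phi_a$ lie in the complexification
of one $A_{cd}$ with $c$ standard.
Both sums in the definition are fixed by conjugation.
Hence $\beta_{v,P,\tau}\in K$.

\subsection{The field $K_0$ and the base point}
We also need a random projection, in the manner of \cite{JL}.
Let $\vol$ be the Fubini--Study volume on $Y$.
By Lemma~\ref{lm:deg}~i), $\mu_1:=(2\pi)^{-n}\vol$ has mass at most $N$.
Put $C_0:=2^7(n+2)^2(2\pi)^n$.
Let $r$ be a large standard integer that depends only on $n$, to be fixed below.
For $\ell_1,\ldots,\ell_r\in\{\pm1\}^N$, put
\[
\kappa(\xi,\zeta):=\frac1r\sum_{i=1}^r(\ell_i^T\xi)\overline{(\ell_i^T\zeta)}-\zeta^*\xi .
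\]
Let $\mu_2$ be the measure whose density with respect to $\vol$ is
\[
\frac{r}{3C_0(2\pi)^n}\int_{B_{2/3}(\xi)}|\kappa(\xi,\zeta)|^2\,d\vol(\zeta)
\]
at points $\xi$ with $\vol B_{2/3}(\xi)\leq C_0$, and is zero elsewhere.
For independent random signs and unit vectors $\xi,\zeta$,
the mean of $|\kappa(\xi,\zeta)|^2$ is at most $3/r$.
So we can fix the $\ell_i$ such that $\mu_2$ has mass at most $N$.

Let $K_0\subseteq K$ be a countable subfield that contains all ratios
$\ell_i^Te/\ell_j^Te$, is closed under each $\partial/\partial x_i$,
and contains all $\beta_{v,P,\tau}$ with $v\in K_0^n$.
It is obtained by closing up countably many times.
Apply Proposition~\ref{pr:pt} to $\mu_1$, $\mu_2$, and small standard multiples of
all $\mu_v,\rho_v$ with $v\in K_0^n$. We get a quasi-real point $z_0$ such that
\begin{equation}\label{fin}
\mu_v(B_1(z_0)) \mbox{ and } \rho_v(B_1(z_0))
\mbox{ are finite for all coordinate systems } v\in K_0^n .
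\end{equation}

Moreover, $\vol B_1(z_0)\leq C_0$. So the bound for $\mu_2(B_1(z_0))$ shows that the
integral of $|\kappa|^2$ over $B_{1/3}(z_0)\times B_{1/3}(z_0)$ is at most $C/r$.
Here and in the next sentence, $C$ depends only on $n$.
Apply the mean value inequality for plurisubharmonic functions on analytic sets
in each variable, in the affine chart centered at $z_0$, to get
$|\kappa|^2\leq C/r$ for pairs of points in the closure of $B_{1/4}(z_0)$.
(The constant in that inequality does not depend on the ambient dimension.)
Fix $r$ so large that on this closed ball the projection
$\xi\mapsto[\ell_1^T\xi:\cdots:\ell_r^T\xi]$ is defined
and changes distances by less than $1/8$.

Choose $j$ with $|\ell_j^Te(z_0)|$ maximal, and put
$u^0:=(\ell_i^Te/\ell_j^Te)_i\in K_0^r$.
For a small standard ball $\Omega^0$ about $\st u^0(z_0)$,
no point at distance $1/4$ from $z_0$ is mapped into $\Omega^0$. So
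\begin{equation}\label{U0}
u^0:\ U^0:=B_{1/4}(z_0)\cap(u^0)^{-1}(\Omega^0)\longrightarrow\Omega^0
\end{equation}
is proper. Its fibers are compact analytic subsets of an affine space,
so they are zero-dimensional.

\subsection{Charts}

\begin{defi}
A {\it chart} is a triple $(v,P,W)$, where $v\in K_0^n$ is a coordinate system,
$P$ is a box, and $W$ is a connected component of $v^{-1}(P)\subseteq X_v$
which, apart from a proper subvariety, lies in $B_{1/4}(z_0)$.
A quasi-real point $z$ {\it lies in} the chart if $z\in W$ and $\st v(z)\in P$.
\end{defi}

A quasi-real point is an unramified point of $X_v$, because $J\in K_0$.
The bounds \eqref{fin} have three consequences.
\begin{itemize}
\item For given $v$ and $P$, the degrees of the maps $W\to P$ have a standard sum.
In particular, there are only countably many charts.
\item By purity, the branch locus of $W\to P$ is the image of the ramification
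divisor. So it has finite volume. Let $H_W\subseteq P$ be its shadow.
\item For $b\in K_0$, the closure of $(v,b)(W)$ is a hypersurface in $P\times\PP^1$.
Its volume is at most the sum of the $\mu_{v'}(B_1(z_0))$,
over the coordinate systems $v'$ among the $n$-element subtuples of $(v,b)$.
Let $\Gamma_{W,b}$ be its shadow.
\end{itemize}
By Lemma~\ref{lm:bis}, $H_W$ and $\Gamma_{W,b}$ are standard proper analytic subsets
of $P$ and $P\times\PP^1$. In the same way, the analytic set $u^0(U^0)$
in \eqref{U0} has finite volume.

\begin{lemma}\label{lm:new}
Let $(u,\Omega,U)$ be either $(u^0,\Omega^0,U^0)$, or
$((v,b),P\times\cpx,W)$ for a chart $(v,P,W)$ and some $b\in K_0$.
Let $z\in U$ be quasi-real with $y:=\st u(z)\in\Omega$.
Let $\pi$ be a rational linear map to $\cpx^n$ such that $y$ is isolated in
$\st u(U)\cap\pi^{-1}(\pi y)$.
Then $z$ lies in a chart with the coordinate system $\pi u$.
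\end{lemma}
\begin{proof}
Apply Lemma~\ref{lm:bis}~ii) to the closure of $u(U)$ in $\Omega$.
Since $y$ is real, the polydisc there can be taken to be a box $P'$.
The map $\pi$ is finite on a nonempty open part of this $n$-dimensional set,
so $v':=\pi u$ is a coordinate system.
Let $W'\subseteq X_{v'}$ be the component over $P'$ that contains $z$.

Remove a proper subvariety, so that all the birational models agree and $u$
is holomorphic. The normal space $W'$ stays connected,
and $U$ is open and closed in $u^{-1}(\Omega)$.
No point of $W'\cap U$ is mapped to $\partial\Omega'$.
So $W'\cap U\cap u^{-1}(\Omega')$ is open and closed in $W'$.
It contains points near $z$, so it equals $W'$. Hence $(v',P',W')$ is a chart.
\end{proof}

\begin{lemma}\label{lm:sep}
Let $(v,P,W)$ be a chart, and let $a\in\re^n\cap P\setminus H_W$.
There is $b\in K_0$ such that, for every $a'\approx a$, the values of $b$ at the
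points of $W$ over $a'$ are finite and have distinct nonreal standard parts.
\end{lemma}
\begin{proof}
Choose a closed standard ball of radius $3\rho$ about $a$ in $P\setminus H_W$.
Over it, $W$ is a disjoint union of sheets.
Let $\tau\in\mathbb{Q}^n$ satisfy $|\tau-a|<\eps<\rho$,
and let $b:=\beta_{v,P,\tau}$.
Let $\phi$ be the vector of functions in \eqref{lag}.

On each sheet, $c^T\phi$ has $L^2$ norm at most $C|c|$ in the variable $v$,
where $C$ is standard and independent of $\tau$.
So $\phi$ is holomorphic there.
It has a standard bound on the ball of radius $2\rho$,
and hence a standard Lipschitz constant on the ball of radius $\rho$.
Both are independent of $\tau$.
At the point of the sheet over $\tau'$, it is a coordinate unit vector.
Therefore the value of $b$ over $a'$ on this sheet is within $C'\eps$ of the number
$\chi$ attached to that point, with $C'$ standard and independent of $\tau$.
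These numbers are distinct elements of the standard finite set \eqref{chi}.
So a small standard $\eps$ gives the conclusion.
\end{proof}

\section{Moving along a curve}\label{sc:cur}

This section is independent of the previous two.
Let $\Delta$ be a standard disc about $0$,
let $S$ be a connected internal Riemann surface,
and let $t:S\to\Delta$ be a proper holomorphic map of standard degree $\nu$.
Let $z\in S$ be an unramified point with $t(z)=0$.
An internal meromorphic function $\gamma$ on $S$ is {\it tame} if
\begin{itemize}
\item there is a standard closed discrete set $E(\gamma)\subseteq\Delta$ such that
$\gamma$ is finite at all points with $\st t\in\Delta\setminus E(\gamma)$, and
\item the number of its poles with $t\approx0$, counted with multiplicity, is standard.
\end{itemize}

\begin{prop}\label{pr:cur}
Let $\gamma_0,\gamma_1,\ldots$ be tame functions that are holomorphic at $z$. Assume:
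\begin{itemize}
\item[a)] their derivatives at $z$ with respect to $t$, of all standard orders
$\geq0$, lie in a countable field $F\subseteq\bC$ with $\st F\subseteq\re\cup\{\infty\}$;
\item[b)] over some standard point of $\Delta\setminus E(\gamma_0)$,
the $\nu$ values of $\gamma_0$ have distinct standard parts.
\end{itemize}
Then there is a standard $l$ such that the following holds for
\[
h:=d^l\gamma_0/dt^l,\qquad Q:=hh''/(h')^2 .
\]
For every countable set $\Theta\subseteq\re$, there is $z'\in S$ with
$\st t(z')\in\Delta$ and $\st\gamma_j(z')\in\re\cup\{\infty\}$ for all $j$,
such that either $\st t(z')\in\re\setminus\Theta$,
or $h'\not\equiv0$ and $\st Q(z')\in\re\setminus\Theta$.
\end{prop}

The idea is to follow a real branch from $z$ outward, through the finitely many
scales at which something happens. Either the branch reaches a standard distance,
or it runs between two singular points, and then $Q$ must vary.

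\begin{proof}
Call a function {\it bounded} if it is holomorphic, with a standard bound,
over some standard disc about $0$.
Call a monic polynomial in $t$ {\it small} if its degree is standard
and its roots are infinitesimal.
By the maximum principle, a tame function becomes bounded
after multiplication by a small polynomial.
Let $\eta:=p_0\gamma_0$ be bounded, with $p_0$ small.
Let $\Phi(t,T)$ be its characteristic polynomial,
which is monic of degree $\nu$ in $T$ and has bounded coefficients.
By b) and the identity theorem on $\Delta\setminus E(\gamma_0)$,
the standard part of the discriminant of $\Phi$ is not identically zero.
So the discriminant is a small polynomial $p_1$
times a bounded function with bounded inverse.
Put $l:=\deg p_1+1$. Choose $\theta_1,\theta_2\in\re\setminus\Theta$ with
\[
1<\theta_1<1+\frac1{l+\deg p_0},\qquad \theta_2>1+\nu .
\]
Choose a standard $r_0>0$ such that $\eta$ is bounded over $|t|\leq r_0$
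and the standard part of the discriminant has no zero with $0<|t|\leq r_0$.
Choose a standard $\theta_0\in(0,r_0)$ such that $\pm\theta_0$ lie outside $\Theta$
and outside all $E(\gamma_j)$.

Fix a standard $J$. We shall find a point at which
$\st\gamma_j\in\re\cup\{\infty\}$ for $j\leq J$,
and at which one of the following four conditions holds:
\begin{equation}\label{four}
t=\pm\theta_0;\qquad t\approx0\ \mbox{ and }\ \st Q=\theta_i\quad(i=1,2).
\end{equation}
This suffices. One of the four occurs for infinitely many $J$, and saturation applies.

\step{I} {\it Reduction to formal series.}
Let $\mc{G}:=\{\gamma_0,\ldots,\gamma_J,h,h',h''\}$.
By Lagrange interpolation and implicit differentiation, we can write
\[
\gamma=R_\gamma(t,\eta)/p(t)\qquad(\gamma\in\mc{G}).
\]
Here $p$ is a small polynomial divisible by $tp_0p_1$, each $R_\gamma$ is a
polynomial in $T$ with bounded coefficients, and $R_{\gamma_0}/p=T/p_0$.
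A bounded function of $t$ has a Taylor series in $\mc{O}[[t]]$,
formed by the terms of standard order. After truncation at a standard order $M$,
the remainder is at most a standard multiple of $|t|^M$.

Let $F_1$ be the countable field generated by $F$, the roots of $p$,
and the Taylor coefficients of $\Phi$ and the $R_\gamma$.
By Lemma~\ref{lm:emb}, there is an embedding $\iota:F_1\to\bC$
that preserves $\st$ and maps $F$ into $\bR$.
Until Step V, the symbols $\Phi,R_\gamma,p,p_0,p_1$ denote
the formal series obtained by applying $\iota$ to the coefficients.

A ring $V$ with $\mc{O}\subseteq V\subseteq\bC$ is a valuation ring that is stable
under conjugation. Let $\mathfrak{m}_V$ be its maximal ideal.
The residue field $V/\mathfrak{m}_V$ is algebraically closed,
and its real elements form a real closed field.
Call $V$ {\it good} if, for one of the substitutions $t=\pm s^{\nu!}$,
the reduction of $\Phi$ has a root $\hat\eta\in(V/\mathfrak{m}_V)[[s]]$
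for which all the Laurent series
\[
\hat\gamma:=R_\gamma(t,\hat\eta)/p(t)\qquad(\gamma\in\mc{G})
\]
have real coefficients. By a), the branch through $z$ shows that $\bC$ is good.

For an infinitesimal $\delta\neq0$, define
\begin{align*}
V_\delta&:=\{a:\ |a|\leq|\delta|^{-M}\mbox{ for some standard }M\geq1\},\\
V'_\delta&:=\{a:\ |a|\leq|\delta|^{-1/M}\mbox{ for all standard }M\geq1\}.
\end{align*}
As $\delta$ runs over the nonzero roots of $p$, the distinct rings form a finite chain
\begin{equation}\label{chain}
\bC\supseteq V_{\delta_1}\supseteq V'_{\delta_1}\supseteq V_{\delta_2}
\supseteq V'_{\delta_2}\supseteq\cdots\supseteq\mc{O}.
\end{equation}
We pass goodness down this chain.

\step{II} {\it Between two scales.}
Let $V\supseteq V'$ be consecutive in \eqref{chain},
and not of the form $V_\delta\supseteq V'_\delta$.
We show that if $V$ is good, then $V'$ is good.
Every root of $p$ in $\mathfrak{m}_{V'}$ lies in $\mathfrak{m}_V$.
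So over the valuation ring $\mc{V}:=V'/\mathfrak{m}_V$,
both $p$ and the discriminant are a power of $t$ times a unit of $\mc{V}[[t]]$.
It therefore suffices to show that the coefficients of $\hat\eta$ lie in $\mc{V}$,
because we can then reduce them. This is a form of Abhyankar's lemma.

Let $cs^q$ be a term of $\hat\eta$, and put $D:=\prod_{0\leq i<q}(s\,d/ds-i)$.
The algebra $\mc{V}[[t]][1/t][T]/(\Phi)$ is \'etale,
so the derivation $s\,d/ds=\nu!\,t\,d/dt$ acts on it.
Hence the characteristic polynomial of $s^{-q}DT$
has coefficients in $\mc{V}[[s]][1/s]$.
Its roots are power series in $s$, since $D$ kills the terms of order below $q$
in every root of $\Phi$. So its coefficients lie in $\mc{V}[[s]]$.
Setting $s=0$ shows that $q!\,c$ is integral over $\mc{V}$. Thus $c\in\mc{V}$.

\step{III} {\it Inside one scale.}
Suppose $V_\delta$ is good. Its residue field $\kk$ is Robinson's asymptotic field
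\cite{LR}. It is complete for the nonarchimedean absolute value
$\|a\|:=\exp(-\st(\log|a|/\log|\delta|))$.
Its valuation ring $\kk^\circ$ is the image of $V'_\delta$.
Call $(t_1,\eta_1)\in\kk^2$ a {\it real point} if
\[
t_1\mbox{ is real},\quad\|t_1\|<1,\quad p(t_1)\neq0,\quad\Phi(t_1,\eta_1)=0,
\]
and all the values $R_\gamma(t_1,\eta_1)/p(t_1)$ are real.
We claim that one of the following holds:
\begin{itemize}
\item[(A)] at some real point, $h'\neq0$ and $\st Q\in\{\theta_1,\theta_2\}$;
\item[(B)] there are real points with $\|t_1\|$ arbitrarily close to $1$.
\end{itemize}

Let $\Psi$ be the minimal polynomial of $\hat\gamma_0$
over the fraction field of $\kk^\circ[[t]]$.
This ring is integrally closed, because $\kk^\circ$ has rank one.
So the minimal polynomial of $\hat\eta=p_0\hat\gamma_0$
is a factor of $\Phi$ over $\kk^\circ[[t]]$.
It follows that $\Psi$ has coefficients in $\kk^\circ[[t]][1/p]$,
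and that each $\hat\gamma$ is a polynomial in $\hat\gamma_0$ over this ring,
of degree less than $\deg\Psi$.
By uniqueness, all these coefficients are fixed by conjugation.
Hence, for real $t_1$ with $\|t_1\|<1$ and $p(t_1)\neq0$,
every real root of $\Psi(t_1,\cdot)$ gives a real point.

Fix a real $\varrho>0$ in $\kk$ with $\|\varrho\|<1$ and $p(\pm\varrho)\neq0$.
By Weierstrass preparation, a real element of $\kk^\circ[[t]][1/p]$ has the same sign
on $[-\varrho,\varrho]$ as some rational function.
By the Tarski--Seidenberg theorem, a first order condition on the values of finitely
many such elements therefore defines a finite union of points and intervals.
On an interval without zeros of $p$, the real roots of $\Psi$ are simple.
Their number is locally constant, hence constant, and each is an analytic
function of $t$. For the same reason, rational expressions in a root and its
derivatives obey the intermediate value theorem,
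and they decrease on intervals where their derivative is negative.

On either side of a real zero $a$ of $p$, a real root of $\Psi$
is a convergent Puiseux series.
If it has a nonintegral exponent, then the least one is below $l$.
Indeed, the corresponding root of $\Phi$ differs from one of its Puiseux conjugates
at its least nonintegral exponent, the discriminant has order at most $\deg p_1$,
and division by $p_0$ does not raise that exponent.
So there are two cases. Either the series is a power series,
and the root continues across $a$, or
\begin{equation}\label{pole}
h\sim c\,|t-a|^{-\lambda}\qquad\mbox{with } c\neq0,\quad
1/\nu\leq\lambda\leq l+\deg p_0 .
\end{equation}

Start from the root $\hat\gamma_0$ on one side of $0$,
and continue it in both directions as far as possible.
If it reaches $\varrho$ or $-\varrho$ for every choice of $\varrho$, then (B) holds.
Otherwise we get an interval with the behavior \eqref{pole} at both ends.
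At both ends, $h/h'\to0$ and $Q\to1+1/\lambda\in(\theta_1,\theta_2)$. Note that
\[
(h/h')'=1-Q .
\]
Take a standard $\eps>0$ with $\theta_1-\eps>1$.
If $Q$ stayed in $[\theta_1-\eps,\theta_2+\eps]$,
then $h/h'$ would have no poles and would be strictly decreasing.
This is impossible, as it tends to $0$ at both ends.
So $Q$ takes every value near $\theta_1$ or every value near $\theta_2$.
Infinitely many of these values have that standard part,
and $p,h'$ have only finitely many zeros. This gives (A).

\step{IV} {\it Leaving a scale.}
We show that (B) implies that $V'_\delta$ is good.
We can assume that the $t_1$ in (B) have one sign,
and write $t_1=\pm s_1^{\nu!}$ with $s_1>0$.
Over the residue field of $\kk^\circ$, factor $\Phi=\prod_i(T-\hat\eta_i(s))$.
Given $M$, truncate each $\hat\eta_i$ at order $M$
and lift it to $\eta_i^M\in\kk^\circ[s]$.
Below order $M$, the coefficients of $\Phi-\prod_i(T-\eta_i^M)$ are finitely many
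elements of norm less than $1$.
When $\|s_1\|$ is close enough to $1$, their norms are below $\|s_1\|^M$.
So for some $i$,
\[
\|\eta_1-\eta_i^M(s_1)\|\leq\|s_1\|^{M/\nu},\qquad
\|p(t_1)\|\geq\|s_1\|^{\nu!\deg p}.
\]
Put $M':=M/\nu-\nu!\deg p$. In the same way, the value of each $\gamma\in\mc{G}$
at the real point is within $\|s_1\|^{M'}$ of the value at $s_1$ of a lifted
truncation of $R_\gamma(t,\hat\eta_i)/p$.
If this series had a nonreal coefficient of order below $M'$, then the first such
coefficient would give that value of $\gamma$ a nonzero imaginary part.
So all its coefficients of order below $M'$ are real.
One index $i$ occurs for infinitely many $M$, and it shows that $V'_\delta$ is good.

\step{V} {\it Return to $S$.}
By Steps II--IV, either (A) holds at some scale, or $\mc{O}$ is good.

Suppose (A) holds at the scale $\delta$. Lift the real point to $\bC^2$.
By Lemma~\ref{lm:emb}~i), $\iota^{-1}$ extends to its coordinates, preserving $\st$.
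Let $(t_2,\eta_2)$ be the image, and let $\delta':=\iota^{-1}(\delta)$.
Comparisons with powers of $\delta$ become comparisons with powers of $\delta'$.
So $|t_2|\leq|\delta'|^{1/M_0}$ and $|p(t_2)|\geq|\delta'|^{M_0}$
for a standard $M_0$, where we now use the original functions again.
By the bound on Taylor remainders,
$\Phi(t_2,\eta_2)$ is smaller than every standard power of $\delta'$.
Hence some $z'\in S$ over $t_2$ has $\eta(z')-\eta_2$ smaller than every such power.
Each $\gamma(z')$, $\gamma\in\mc{G}$, is therefore given to any standard power
of $\delta'$ by a truncation of $R_\gamma/p$ at $(t_2,\eta_2)$.
In particular, $|h'(z')|$ exceeds some standard power of $|\delta'|$.
So the $\gamma_j$ and $Q$ have the same standard parts at $z'$ as at the real point.
This gives \eqref{four}.

Suppose $\mc{O}$ is good. Since $\iota$ preserves $\st$, the series $\hat\eta$ is a
convergent Puiseux root of the standard part of the original $\Phi$.
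Over compact parts of the half disc $\{|t|<r_0,\ \pm\operatorname{Re}t>0\}$,
the surface $S$ splits into $\nu$ sheets, and one of them corresponds to $\hat\eta$.
On this sheet, $\st\gamma_j$ is holomorphic outside $E(\gamma_j)$,
and it equals $\hat\gamma_j$ near $0$ for $j\leq J$.
By the identity theorem, it is real at all real points outside $E(\gamma_j)$.
The point of this sheet over $\pm\theta_0$ satisfies \eqref{four}.
\end{proof}

\section{Proof of the degree bound}\label{sc:end}

We return to the setting of \S\ref{sc:ch}.
Let $0\leq s\leq n$, $w\in K_0^s$ and $a\in\re^s$.
Call $a$ {\it generic} for $w$ if the following holds for every chart $(v,P,W)$
whose first $s$ coordinates are $w$: if the slice
$\Pi:=\{y\in P:\ y_1=a_1,\ldots,y_s=a_s\}$ is not empty, then
\[
\Pi\not\subseteq H_W,\qquad
\Pi\times\PP^1\not\subseteq\Gamma_{W,b}\quad\mbox{for all }b\in K_0 .
\]
For $s=0$ this is true. A proper analytic subset of a connected manifold contains at
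most countably many disjoint hypersurfaces, and there are countably many charts.
So, if $s<n$ and $a$ is generic for $w$, then for each $b\in K_0$ the pair $(a,a')$
is generic for $(w,b)$, except for countably many $a'\in\re$.

\begin{prop}\label{pr:ind}
For each $s=0,\ldots,n$, there is a quasi-real point $z$ that lies in a chart
$(v,P,W)$, such that $(\st v_1(z),\ldots,\st v_s(z))$ is generic for $(v_1,\ldots,v_s)$.
\end{prop}
\begin{proof}
The shadow of $u^0(U^0)$ has dimension at most $n$.
So $\st u^0(z_0)$ is isolated in its fiber under some rational linear map to $\cpx^n$.
Lemma~\ref{lm:new} gives the case $s=0$.
Assume the statement for some $s<n$.
Put $a:=\st v(z)$, and let $\Pi$ be the slice of $P$ defined by $a_1,\ldots,a_s$.

\step{I} {\it The curve.}
Call $a'\in\re$ {\it exceptional} if, for some $b\in K_0$,
either $(a_1,\ldots,a_s,a')$ is not generic for $(v_1,\ldots,v_s,b)$,
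or $\Pi\times\{a'\}\subseteq\Gamma_{W,b}$.
There are countably many exceptional numbers.
Let $F_0\subseteq\re$ be a countable field that contains them,
and that contains all finite $\st b(z)$ with $b\in K_0$.
Choose $c\in\re$ transcendental over $F_0$. Then each
\[
Z_b:=\{y\in\Pi:\ (y,c)\in\Gamma_{W,b}\}
\]
is a proper analytic subset of $\Pi$, and so is $H_W\cap\Pi$. Choose a real vector
\[
\lambda=(0,\ldots,0,\lambda_{s+1},\ldots,\lambda_{n-1},1)
\]
such that $c,\lambda_{s+1},\ldots,\lambda_{n-1}$ are algebraically independent
over $F_0$, and such that the line $a+\cpx\lambda$ meets $H_W$ and each $Z_b$
in a discrete set. Almost every choice works.

Let $\Delta$ be a standard disc about $0$ with $a+\overline\Delta\lambda\subseteq P$.
Take the preimage in $W$ of $\{v(z)+t\lambda:\ t\in\Delta\}$,
and let $S$ be the normalization of its irreducible component through $z$.
Then $t:S\to\Delta$ is proper of standard degree $\nu$, and it is unramified at $z$.

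\step{II} {\it The hypotheses of Proposition~\ref{pr:cur}.}
We take the functions $1/(b-c)$ with $b\in K_0$, restricted to $S$.
They are holomorphic at $z$, because $c\notin F_0$.
The function $1/(b-c)$ is finite wherever $a+(\st t)\lambda\notin Z_b$,
and this excludes only a discrete subset of $\Delta$.

If it has poles with $t\approx0$, then $(a,c)$ is isolated in the intersection of
$\Gamma_{W,b}$ with the line through it in the direction $(\lambda,0)$.
Apply Lemma~\ref{lm:bis}~ii) to the projection along this direction.
For every $c'\approx c$, it bounds the number of points of $S$ with $t\approx0$
and $b=c'$ by one standard number.
A zero of $b-c$ of multiplicity $i$ splits into $i$ such points
when $c'\neq c$ is close enough to $c$. So $1/(b-c)$ is tame.

On $S$ we have $d/dt=\sum_i\lambda_i\,\partial/\partial v_i$,
and $K_0$ is closed under each $\partial/\partial v_i$.
So all the derivatives at $z$ lie in $F:=K_0(z)(c,\lambda)$,
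where $K_0(z):=\{b(z):b\in K_0\}$.
The residue field of $K_0(z)$ lies in $F_0$.
By the algebraic independence, the residue field of $F$ lies in
$\Theta:=F_0(c,\lambda)\subseteq\re$. This gives a).

Choose a standard real $t_0\in\Delta$ with $a+t_0\lambda\notin H_W$.
Let $b$ be given by Lemma~\ref{lm:sep} at this point.
Its values there have nonreal standard parts, so $a+t_0\lambda\notin Z_b$.
Hence $\gamma_0:=1/(b-c)$ satisfies b).

\step{III} {\it The new point.}
Let $z'\in S$ be given by Proposition~\ref{pr:cur} for the set $\Theta$.
A subvariety of $X_v$ that does not contain $z$ meets $S$ in a discrete set.
By saturation, we can therefore move $z'$ slightly on $S$, keeping the relevant
standard parts, so that $z'\in X$ and all nonzero elements of $K_0$
are holomorphic and nonzero at $z'$.
We can also avoid the poles of $\gamma_0$ and, if $h'\not\equiv0$, the zeros of $h'$.
Then $z'$ is quasi-real, it lies in the chart $(v,P,W)$, and $\st v(z')\in\Pi$.

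Some $b\in K_0$ has $a':=\st b(z')\in\re\setminus F_0$.
If not, then as in Step II the residue field of $K_0(z')(c,\lambda)$ lies in $\Theta$.
So $\st t(z')=\st v_n(z')-a_n\in\Theta$,
and $\st Q(z')\in\Theta\cup\{\infty\}$ when $Q$ is defined.
This contradicts Proposition~\ref{pr:cur}.

Since $a'$ is not exceptional, the set $\{y\in\Pi:\ (y,a')\in\Gamma_{W,b}\}$
is a proper analytic subset of $\Pi$.
Choose a rational vector $\lambda'\neq0$ parallel to $\Pi$ such that the line
$\st v(z')+\cpx\lambda'$ meets this set discretely.
Let $\pi:\cpx^{n+1}\to\cpx^n$ be a rational linear map with kernel $\cpx(\lambda',0)$,
such that $\pi(v,b)$ begins with $v_1,\ldots,v_s,b$.
By Lemma~\ref{lm:new}, $z'$ lies in a chart with the coordinate system $\pi(v,b)$.
The tuple $(a_1,\ldots,a_s,a')$ is generic for its first $s+1$ coordinates.
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
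Suppose the theorem fails, and make the constructions of
\S\ref{sc:pt} and \S\ref{sc:ch}.
Proposition~\ref{pr:ind} with $s=n$ gives a quasi-real point $z$ in a chart $(v,P,W)$,
with $\st v(z)\in\re^n\cap P\setminus H_W$.
By Lemma~\ref{lm:sep}, some $b\in K_0$ has a finite nonreal standard part at $z$.
This contradicts the fact that $z$ is quasi-real.
\end{proof}

\section{Discussions}\label{sc:dis}

\subsection{The constant $C_n$}
Theorem~\ref{thm:h17} and \eqref{lower} give $D(n,d)=\Theta_n(d)$ for each $n\geq2$.
The proof is by compactness, and it gives no value for $C_n$.
For quartics, the degree of a multiplier must grow at least linearly
in $n$ \cite{BGP}. We do not know whether $C_n$ can be taken polynomial in $n$.

\subsection{Certificates for closed sets}
The identity \eqref{cert} shows that an open set is empty.
It does not control where the $\sigma_I$ vanish.
The full Positivstellensatz does control this, and the bounds of \cite{LPR}
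cover that stronger form. Our theorems do not.
For it, lower bounds exponential in $n$ are known \cite{GV}.
This is why Theorem~\ref{thm:rlx}~ii) perturbs singular constraints.

\subsection{Relaxations without denominators}
The relaxation \eqref{rlx} is an SDP for each fixed $\gamma$,
and $f_k$ is found by bisection. A relaxation of \cite{Nie19} is a single SDP.
Our results do not bound the order at which that hierarchy becomes tight.
It is natural to ask whether an order linear in the degrees of the data and of the
Lagrange multiplier expressions is enough for it.

\begin{thebibliography}{99}

\bibitem{Art} E.~Artin,
\"Uber die Zerlegung definiter Funktionen in Quadrate,
{\it Abh. Math. Sem. Univ. Hamburg} 5 (1927).

\bibitem{Bis} E.~Bishop,
Conditions for the analyticity of certain sets,
{\it Michigan Math. J.} 11 (1964).

\bibitem{BGP} G.~Blekherman, J.~Gouveia and J.~Pfeiffer,
Sums of squares on the hypercube, {\it Math. Z.} 284 (2016).

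\bibitem{BSSV} G.~Blekherman, R.~Sinn, G.~G.~Smith and M.~Velasco,
Nonnegativity certificates on real algebraic surfaces, arXiv:2409.08834.

\bibitem{BSV} G.~Blekherman, G.~G.~Smith and M.~Velasco,
Sharp degree bounds for sum-of-squares certificates on projective curves,
{\it J. Math. Pures Appl.} 129 (2019).

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy,
{\it Real Algebraic Geometry}, Springer, 1998.

\bibitem{Bro} W.~D.~Brownawell,
Bounds for the degrees in the Nullstellensatz, {\it Ann. of Math.} 126 (1987).

\bibitem{Chi} E.~M.~Chirka, {\it Complex Analytic Sets}, Kluwer, 1989.

\bibitem{Dem} J.-P.~Demailly,
Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe
semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete,
{\it Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).

\bibitem{DS} L.~van den Dries and K.~Schmidt,
Bounds in the theory of polynomial rings over fields. A nonstandard approach,
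{\it Invent. Math.} 76 (1984).

\bibitem{For} J.~Forster,
A linear lower bound on the unbounded error probabilistic communication complexity,
{\it J. Comput. System Sci.} 65 (2002).

\bibitem{GV} D.~Grigoriev and N.~Vorobjov,
Complexity of Null- and Positivstellensatz proofs,
{\it Ann. Pure Appl. Logic} 113 (2002).

\bibitem{HHM} D.~Haskell, E.~Hrushovski and D.~Macpherson,
Definable sets in algebraically closed valued fields: elimination of imaginaries,
{\it J. Reine Angew. Math.} 597 (2006).

\bibitem{Hil} D.~Hilbert,
\"Uber tern\"are definite Formen, {\it Acta Math.} 17 (1893).

\bibitem{JL} W.~B.~Johnson and J.~Lindenstrauss,
Extensions of Lipschitz mappings into a Hilbert space,
{\it Contemp. Math.} 26 (1984).

\bibitem{Las} J.~B.~Lasserre,
Global optimization with polynomials and the problem of moments,
{\it SIAM J. Optim.} 11 (2001).

\bibitem{LR} A.~H.~Lightstone and A.~Robinson,
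{\it Nonarchimedean Fields and Asymptotic Expansions}, North-Holland, 1975.

\bibitem{LPR} H.~Lombardi, D.~Perrucci and M.-F.~Roy,
An elementary recursive bound for effective Positivstellensatz
and Hilbert's 17th problem, {\it Mem. Amer. Math. Soc.} 263 (2020).

\bibitem{Nie13} J.~Nie,
An exact Jacobian SDP relaxation for polynomial optimization,
{\it Math. Program.} 137 (2013).

\bibitem{Nie14} J.~Nie,
Optimality conditions and finite convergence of Lasserre's hierarchy,
{\it Math. Program.} 146 (2014).

\bibitem{Nie19} J.~Nie,
Tight relaxations for polynomial optimization and Lagrange multiplier expressions,
{\it Math. Program.} 178 (2019).

\bibitem{NDS} J.~Nie, J.~Demmel and B.~Sturmfels,
Minimizing polynomials via sum of squares over the gradient ideal,
{\it Math. Program.} 106 (2006).

\bibitem{Ohs} T.~Ohsawa,
On the extension of $L^2$ holomorphic functions II,
{\it Publ. RIMS Kyoto Univ.} 24 (1988).

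\bibitem{Rez} B.~Reznick,
Uniform denominators in Hilbert's seventeenth problem, {\it Math. Z.} 220 (1995).

\bibitem{Sko} H.~Skoda,
Morphismes surjectifs de fibr\'es vectoriels semi-positifs,
{\it Ann. Sci. \'Ecole Norm. Sup.} 11 (1978).

\bibitem{Var} D.~Varolin,
Geometry of Hermitian algebraic functions. Quotients of squared norms,
{\it Amer. J. Math.} 130 (2008).

\end{thebibliography}

\end{document}
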